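\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{definition}[thm]{\bf Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\Aut{\operatorname{Aut}}
\def\diag{\operatorname{diag}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\s{\mathfrak{s}}
\def\G{\mathcal{G}}
\def\V{\mathcal{V}}

\begin{document}
\title{Local rigidity of actions of solvable groups on the boundaries of symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G=KAN$ be a real semisimple Lie group, and $\Gamma$ a subgroup generated by a lattice of $N$ and an element of $A$ which expands it.
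We prove that every small perturbation of the action of $\Gamma$ on any flag manifold of $G$ is smoothly conjugate to an algebraic action on the same flag manifold.
When $G$ is simple of higher rank, the action on the Furstenberg boundary is locally rigid, apart from explicit resonances in types $A$ and $C$.
These results follow from a theorem on real projective varieties which turns perturbations of the action into deformations of the variety.
We also prove that smooth actions of $\Gamma$ with similar dynamics are semialgebraic, with no closeness assumption.
\end{abstract}

\section{Introduction}
Much of what is known about rigidity of smooth actions concerns lattices of higher rank Lie groups and belongs to the Zimmer program \cite{Fisher}.
Local rigidity of the actions of these lattices on flag manifolds is due to Kanai \cite{Kanai}, Katok and Spatzier \cite{KS}, and Brown, Rodriguez Hertz and Wang \cite{BRW}.
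The last two works rely on the dynamics of higher rank abelian subgroups.
Burslem and Wilkinson \cite{BW} found a different source of rigidity.
They classified the faithful analytic actions of the solvable group $\langle a,b\mid aba^{-1}=b^k\rangle$ on the circle and proved that these actions are locally rigid.

Higher dimensional versions have been obtained one family at a time.
Asaoka treated conformal actions on spheres \cite{Asaoka1} and projective actions on products of circles \cite{Asaoka2}.
Okada treated the boundary of the complex hyperbolic space \cite{Okada1}, and then the boundaries of all rank one symmetric spaces \cite{Okada2}.
As in the work of Ghys \cite{Ghys}, the conclusion is that a perturbed action comes from another embedding into the same Lie group.
Each proof rests on a cohomology computation adapted to the family, which in \cite{Okada2} runs through the list of rank one Lie algebras.
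Other rigidity theorems for solvable groups on tori are proved in \cite{WX,HX}.
We know of no earlier result of this kind for the boundary of an irreducible symmetric space of higher rank.

In this paper, we solve the problem for all semisimple groups and all flag manifolds.
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors.
Take $E\in\g$ such that $\ad E$ is diagonalizable over $\R$.
Let $\n$ be the sum of its eigenspaces with positive eigenvalues, and put $N=\exp\n$, $a=\exp E$.

\begin{definition}
A subgroup $\Gamma\subset G$ is a standard subgroup if it is generated by $a$ and a lattice $\Lambda$ of $N$ with $a\Lambda a^{-1}\subset\Lambda$.
It is regular if $a$ lies in the open positive chamber of an Iwasawa decomposition $G=KAN$.
\end{definition}

In rank one this is the definition of \cite{Okada2}.
Let $Q$ be a parabolic subgroup and $l$ the action of $G$ on $G/Q$.
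Write $\hat G$ for the identity component of the automorphism group of the real variety $G/Q$.
We have $\hat G=G$ for the Furstenberg boundary, and for nearly all $G/Q$ on which $G$ acts faithfully (Subsection \ref{ss:alg}).

A fixed point of a diffeomorphism is a \emph{sink} (resp.\ a \emph{source}) if all eigenvalues of the derivative have modulus less (resp.\ greater) than $1$.
If $l(a)$ has a sink with eigenvalues $e^{-\lambda_1},\dots,e^{-\lambda_d}$, we put
\begin{equation}\label{eq:r}
r=\left\lfloor\frac{\lambda_++\kappa}{\lambda_-}\right\rfloor,\qquad \lambda_+=\max\lambda_j,\quad\lambda_-=\min\lambda_j,
\end{equation}
where $\kappa$ is the largest eigenvalue of $\ad E$ on $\n/[\n,\n]$.
Throughout, smooth means $C^\infty$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a standard subgroup of $G$ such that $l(a)$ has a sink and a source in $G/Q$.
This holds for every $Q$ if $\,\Gamma$ is regular.
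If $\rho$ is a smooth action of $\,\Gamma$ on $G/Q$ sufficiently $C^r$-close to $l|_\Gamma$, then there are a homomorphism $\iota:\Gamma\to\hat G$ close to $l|_\Gamma$ and a smooth diffeomorphism $h$ of $G/Q$ such that
\[
\rho(g)=h\circ\iota(g)\circ h^{-1}\qquad(g\in\Gamma).
\]
If $\hat G=G$, then $\iota$ can be chosen to be an embedding as a standard subgroup.
\end{thm}

The theorem also covers non-regular subgroups, such as the groups $\mathbb{Z}\ltimes\mathbb{Z}[1/k]^d$ of \cite{Asaoka1,Asaoka2} acting on Lagrangian Grassmannians and on quadrics of any signature.
There $r=2$.
In rank one, strict local rigidity holds only for the circle and for the quaternionic and octonionic boundaries.
In higher rank it is the rule.

\begin{cor}\label{cor:main}
Let $G$ be simple of real rank at least two, let $\Gamma$ be regular, and assume $\hat G=G$.
Then every smooth action sufficiently $C^r$-close to $l|_\Gamma$ is smoothly conjugate to $l|_\Gamma$, except in the following cases, where $\mathbb{K}=\R$ or $\C$.
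\begin{enumerate}
\item $\g=\mathfrak{sl}(n,\mathbb{K})$, $E=\diag(t_1,\dots,t_n)$ with $t_1>\dots>t_n$, and $t_1+t_n$ equals $2t_2$ or $2t_{n-1}$.
\item $\g=\mathfrak{sp}(2n,\mathbb{K})$, $E$ has eigenvalues $\pm t_i$ with $t_1>\dots>t_n>0$, and $t_1=3t_2$.
\end{enumerate}
In these cases there are non-conjugate actions arbitrarily $C^\infty$-close to $l|_\Gamma$.
\end{cor}

For example, let $n\geq4$ and $k\geq2$ be integers.
The group generated by $\diag(k^{n-1},\dots,k,1)$ and the upper unitriangular integer matrices is locally rigid on every flag manifold of $\R^n$, with $r=n$.

The reason for rigidity is not homogeneity, but the rigidity of the complex variety.
To state this, let $N$ be any simply connected nilpotent Lie group and $E$ a derivation of $\n$ which is diagonalizable with positive eigenvalues.
Put $S=\exp(\R E)\ltimes N$ and $a=\exp E$.
We call $\Gamma=\langle a,\Lambda\rangle\subset S$ a \emph{standard group} if $\Lambda$ is a lattice of $N$ with $a\Lambda a^{-1}\subset\Lambda$.
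We regard a real variety $X$ as a complex variety with a conjugation, whose fixed set is $X(\R)$.
An action of $S$ on $X$ is \emph{algebraic} if it comes from an algebraic action, defined over $\R$, of $T\ltimes N_\C$ for a split torus $T$ with $E\in\operatorname{Lie}T$.

\begin{thm}\label{thm:var}
Let $l$ be an algebraic action of $S$ on a connected smooth real projective variety $X$ such that $N_\C$ has an open orbit and exactly one fixed point $o$.
Then $o$ is a real point and a sink of $l(a)$. Define $r$ by \eqref{eq:r}.
Let $\rho$ be a smooth action of $\,\Gamma$ on a connected manifold $M$ such that
\begin{enumerate}
\item $\rho$ has a common fixed point at which, in some chart, its $r$-jet is sufficiently close to that of $l|_\Gamma$ at $o$, and
\item $\rho(a)$ has at most one source.
\end{enumerate}
Then there are a real projective variety $X'$, which is a small deformation of $X$, and an action $l'$ of $S$ by automorphisms of $X'$, such that $\rho$ is smoothly conjugate to the action $l'|_\Gamma$ on $X'(\R)$.
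If $H^1(X,T_X)=0$, one can take $X'=X$ and $l'$ close to $l$.

Every smooth action on $X(\R)$ sufficiently $C^r$-close to $l|_\Gamma$ satisfies {\rm(i)} and {\rm(ii)}.
\end{thm}

This applies, for instance, to all smooth Schubert varieties of split groups.
Our last result assumes no closeness.
It is a higher dimensional counterpart of the global theorem of \cite{BW}, under a dynamical hypothesis.

\begin{thm}\label{thm:global}
Let $\rho$ be a smooth action of a standard group $\Gamma$ on a closed connected manifold $M$.
Assume that $\rho(a)$ has a sink which is fixed by $\Gamma$ and lies in every orbit closure, and a source whose orbit and basin are both dense.
Then $M$ has a finite smooth atlas in which all transition maps and all $\rho(g)$ are real analytic and locally semialgebraic.
\end{thm}

Such actions need not be homogeneous.
Let $q$ be a positive definite form of even degree $m+1$ on $\R^d$, and compactify $\R^d$ by the chart $x=y/q(y)$ at infinity.
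Then $\partial/\partial x_i=q\,\partial_i-m^{-1}(\partial_iq)\sum_jy_j\partial_j$, so translations and homotheties extend smoothly to the sphere.

The exponent $r$ is not claimed to be optimal.
When $G$ has rank one and $N$ is not abelian we have $r=3$, whereas $r=2$ suffices by \cite{Okada2}.
We do not know whether $r=1$ suffices in higher rank.

We now describe the proof.
The first steps follow Asaoka and Okada.
The common fixed point persists by a theorem of Stowe, and theorems of Sternberg and Malcev show that the perturbed local action is generated by polynomial vector fields.
The new step is to glue copies of $\C^d$ along the complex flows of these fields.
The result is a compact complex manifold close to $X$, on which $S$ acts.
The obstruction to the gluing is the monodromy of the flows.
It vanishes because it must fix the source of $a$, which lies in the open orbit of $N_\C$.
For flag manifolds, Bott's vanishing theorem then replaces the case-by-case computations of earlier work.
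Finally, the uniqueness of the source lets us extend the conjugacy from the sink to the whole manifold.

Section \ref{s:prel} contains preliminaries, and Section \ref{s:coh} two cohomology computations.
Section \ref{s:nf} gives normal forms of local actions.
The complex manifold is constructed in Section \ref{s:cx}.
In Section \ref{s:act} we prove Theorems \ref{thm:main} and \ref{thm:var} and Corollary \ref{cor:main}.
Theorem \ref{thm:global} is proved in Section \ref{s:glob}.

\section{Preliminaries}\label{s:prel}
\subsection{Standard groups}
Write $\s=\R E\oplus\n$, and let $\n_w$ be the $w$-eigenspace of $\ad E$.
The group $\tilde\Lambda=\bigcup_ja^{-j}\Lambda a^j$ is dense in $N$, and $\Gamma=\langle a\rangle\ltimes\tilde\Lambda$.
For an action of $S$, let $\theta(Y)$ be the vector field generating $\exp(tY)$, so that $g_*\theta(Y)=\theta(\Ad(g)Y)$.
We choose the sign of the bracket of vector fields so that $\theta$ is a homomorphism.

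\begin{lem}\label{lem:open}
For a smooth action of $\langle a\rangle N$, a fixed point of $a$ with open $N$-orbit is a source.
For a smooth action of $S$, every open $N$-orbit contains a nondegenerate zero of $\theta(E)$.
The same holds for holomorphic actions and $N_\C$-orbits.
\end{lem}
\begin{proof}
At a fixed point with open orbit, the tangent space is an equivariant quotient of $\n$.
This gives the first claim and the nondegeneracy.
If $x$ has open orbit, then $\theta(E+\xi)(x)=0$ for some $\xi\in\n$.
The subset $\Ad(N)E$ of $E+\n$ is a neighborhood of $E$ invariant under the expansion $\Ad(a)$, so it is all of $E+\n$.
Writing $E+\xi=\Ad(n)E$, we find that $\theta(E)$ vanishes at $n^{-1}x$.
\end{proof}

\begin{lem}\label{lem:unip}
For any $\sigma:\Gamma\to\mathrm{GL}(d,\R)$, the elements of $\Lambda$ with unipotent image form a subgroup of finite index.
This subgroup is $\Lambda$ if $\sigma$ is sufficiently close to a given representation which is unipotent on $\Lambda$.
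\end{lem}
\begin{proof}
The unipotent elements of a nilpotent linear group form a subgroup, since they lie in the identity component of its Zariski closure.
A solvable subgroup of $\mathrm{GL}(d,\C)$ has a triangularizable normal subgroup of index bounded in terms of $d$ \cite[Theorem 3.6]{Wehrfritz}.
Hence there is $m=m(d)$ such that the commutators $[a^m,b^m]$, $b\in\Lambda$, have unipotent images.
They generate a subgroup of finite index in $\Lambda$, because $\Ad(a^m)-1$ is invertible on $\n/[\n,\n]$.
So there is $m'$, independent of $\sigma$, such that $\sigma(b)^{m'}$ is unipotent for all $b\in\Lambda$.
An $m'$-th root of unity close to $1$ equals $1$.
Applying this to finitely many generators gives the second claim.
\end{proof}

\subsection{Vector fields on a weighted vector space}\label{ss:vf}
Let $\G$ be the group of germs of smooth diffeomorphisms of $(\R^d,0)$, and $J^s$ the group of their $s$-jets.
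Fix $\lambda_1,\dots,\lambda_d>0$, and put $E_0=-\sum\lambda_jy_j\partial_j$.
The \emph{weight} of $y^I\partial_j$ is $\sum_iI_i\lambda_i-\lambda_j$.
The weights form a closed discrete subset of $\R$.
Let $\V_w$ be the span of the monomial fields of weight $w$.
Its elements have degree at most $(w+\lambda_+)/\lambda_-$, they vanish at $0$ if $w\geq0$, and $(\exp E_0)_*$ multiplies them by $e^w$.

Let $Z$ be the group of polynomial automorphisms commuting with $\exp E_0$.
Its Lie algebra is $\V_0$.
For $s\geq\lfloor\lambda_+/\lambda_-\rfloor$ it is the centralizer of $\exp E_0$ in $J^s$.
Let $z\in Z$, and triangularize its linear part over $\C$ within each eigenspace of $E_0$, with diagonal entries $\mu_1,\dots,\mu_d$.
Filtering $\V_w$ by order of vanishing, we see that
\begin{equation}\label{eq:eig}
\text{the eigenvalues of $z_*$ on $\V_w$ are the $\mu_j\mu^{-I}$ with $y^I\partial_j\in\V_w$.}
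\end{equation}

\begin{thm}[Sternberg \cite{Sternberg}]\label{thm:St}
Let $f\in\G$ have a sink at $0$, with eigenvalues $\mu_j$.
\begin{enumerate}
\item For the weights $\lambda_j=-\log|\mu_j|$, the germ $f$ is conjugate to an element of $Z$ whose linear part has eigenvalues of modulus $e^{-\lambda_j}$ on the $(-\lambda_j)$-eigenspace of $E_0$.
\item If $\max|\mu_j|^{s+1}<\min|\mu_j|$, then every germ with the same $s$-jet as $f$ is conjugate to $f$ by a germ with trivial $s$-jet.
\end{enumerate}
\end{thm}

\subsection{Algebraic actions and flag manifolds}\label{ss:alg}
\begin{lem}\label{lem:BB}
Let $X$, $l$ and $o$ be as in Theorem \ref{thm:var}.
\begin{enumerate}
\item The point $o$ is real. It has a Zariski open neighborhood $\Omega$, isomorphic to $\C^d$ over $\R$, on which $\theta(E)=E_0$ for some positive weights $\lambda_j$.
\item There are $n_1=e,n_2,\dots,n_m\in N$ with $X=\bigcup n_i^{-1}\Omega$. In particular, $X(\R)$ is connected.
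\item A diffeomorphism of $X(\R)$ which is $C^1$-close to $l(a)$ has at most one source.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $T$ is the Zariski closure of $\langle a\rangle$.
Apply the theorem of Bia\l ynicki-Birula \cite{BB} to a generic cocharacter whose direction is close to $E$.
It says that exactly one component of $X^T$ has no expanding direction for $a$, and exactly one has no contracting direction.
It also says that if the first component is a point, then its basin is Zariski open and equivariantly isomorphic to the tangent space.

At $x\in X^T$ the map $\n_\C\to T_xX$ is $a$-equivariant.
So $N_\C$ fixes the first component pointwise, and this component is $\{o\}$.
By uniqueness $o$ and its basin $\Omega$ are invariant under conjugation.
Real $T$-eigenfunctions on $\Omega$ whose differentials form a basis at $o$ give the coordinates in (i).

By Borel's fixed point theorem, every $N_\C$-orbit closure contains $o$, so every orbit meets $\Omega$.
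Since $N$ is Zariski dense in $N_\C$, this gives (ii).

By Lemma \ref{lem:open}, the second component is a source $x_+$, and every other fixed point has a contracting direction.
So all sources of a $C^1$-small perturbation are close to $x_+$, and there is at most one fixed point close to $x_+$.
\end{proof}

\begin{lem}\label{lem:flag}
Under the assumptions of Theorem \ref{thm:main}, the action on the complex flag variety $X$ with $X(\R)=G/Q$ satisfies the assumptions of Theorem \ref{thm:var}.
\end{lem}
\begin{proof}
Put $\g_0=\ker\ad E$.
At a fixed point $x$ of $a$, the map $\g\to T_x(G/Q)$ is onto and $a$-equivariant.
So the source has open $N$-orbit, and the sink $o$ is fixed by $\g_0+\n$.
Embed $X$ equivariantly in $\mathbb{P}(V)$, with $V$ an irreducible $\g_\C$-module.
The space $V^{\n}$ is irreducible under $\g_0$ and contains the invariant line $o$, so it equals this line.
Hence $o$ is the only fixed point of $N_\C$.
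\end{proof}

For a flag variety, $H^1(X,T_X)=0$ by Bott \cite{Bott}.
If $G$ acts faithfully on $G/Q$, then $\hat G=G$ by Demazure \cite{Demazure}, unless a simple factor of $\g_\C$ acts as $\mathfrak{sp}(2n,\C)$ on $\mathbb{P}^{2n-1}$, as $\mathfrak{so}(2n+1,\C)$ on a spinor variety (both with $n\geq2$), or as the exceptional algebra $G_2$ on a quadric.
These exceptions do not occur for minimal $Q$: they would require a factor of real rank one, and none of them is the complexified boundary of such a factor.

\subsection{Deformation of complex structures}
\begin{thm}[\cite{Kodaira}, \cite{Kuranishi}]\label{thm:def}
Let $(X,J)$ be a complex projective manifold, and let $J_\nu$ be complex structures converging to $J$ in the $C^\infty$ topology.
\begin{enumerate}
\item If $H^2(X,\mathcal{O})=0$, then $(X,J_\nu)$ is projective for large $\nu$.
\item If $H^1(X,T_X)=0$, then for large $\nu$ there are diffeomorphisms $f_\nu$, converging to the identity in $C^1$, with $f_\nu^*J_\nu=J$.
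\end{enumerate}
\end{thm}

\section{Cohomology of the standard group and of $\n$}\label{s:coh}
The first lemma gives the persistence of the fixed point.
It extends Proposition 4.2 of \cite{Okada2}.

\begin{lem}\label{lem:H1G}
Let $V$ be a finite-dimensional representation of $S$ on which $E$ is diagonalizable with negative eigenvalues.
Then $H^1(\Gamma,V)=0$.
\end{lem}
\begin{proof}
Since $\n$ raises the eigenvalues of $E$, we may pass to the quotients of a filtration.
So assume that $V=\R$, that $N$ acts trivially, and that $a$ acts by $t\in(0,1)$.
Modulo a coboundary, a cocycle $c$ vanishes at $a$.
Then $c|_\Lambda$ is a homomorphism with $c(aba^{-1})=tc(b)$.
It extends to a linear form on $\n/[\n,\n]$, where all eigenvalues of $\Ad(a)$ exceed $1$.
Hence $c=0$.
\end{proof}

The second lemma is needed only for Corollary \ref{cor:main}.

\begin{lem}\label{lem:H1n}
Let $G$ be simple of real rank at least two, and let $\Gamma$ be regular.
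Then $H^1(\n,\g)^a\neq0$ exactly in cases {\rm(i)} and {\rm(ii)} of Corollary \ref{cor:main}.
\end{lem}
\begin{proof}
Choose positive roots of $\g_\C$ which are nonnegative on $E$.
By Kostant's theorem \cite{Kostant}, the highest weights of $H^1(\n_\C,\g_\C)$ under the Levi factor are
\[
\beta-(1+\langle\beta,\alpha^\vee\rangle)\alpha .
\]
Here $\beta$ is the highest root of a simple ideal of $\g_\C$, and $\alpha$ is a simple root with $\alpha(E)>0$.
We have to decide when such a weight vanishes on $E$.

Since the real rank is at least two, $\beta(E)>\alpha(E)$.
This settles the case $\langle\beta,\alpha^\vee\rangle=0$, which includes the case where $\alpha$ and $\beta$ lie in different ideals.
Otherwise, outside types $A$ and $C$, we have $\langle\beta,\alpha^\vee\rangle=1$ and the coefficient of $\alpha$ in $\beta$ is $2$.
The weight is then a positive combination of the other simple roots, and it is positive on $E$.

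There remain the two end roots in type $A$ and the first root in type $C$.
For $\mathfrak{sl}(n,\mathbb{H})$ and $\mathfrak{sp}(p,q)$ these roots vanish on $E$, so they do not occur.
For $\mathfrak{su}(p,q)$ the two end roots agree on $E$.
The weight then takes on $E$ the value of the sum of the remaining simple roots, which is positive.
For $\mathfrak{sl}(n,\mathbb{K})$ the values are $2t_2-t_1-t_n$ and $t_1+t_n-2t_{n-1}$.
For $\mathfrak{sp}(2n,\mathbb{K})$ the value is $3t_2-t_1$.
\end{proof}

\section{Normal forms of local actions}\label{s:nf}
In this section we show that a local action for which $a$ is a contraction is generated by polynomial vector fields, and that these depend continuously on the $r$-jet.
We begin with a uniqueness statement, modelled on the contraction arguments of \cite{Asaoka1,Okada2}.

\begin{lem}\label{lem:flat}
Let $\rho,\rho':\Gamma\to\G$ be homomorphisms with the same Taylor series.
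Assume that $\rho(a)=\rho'(a)$ has a sink at $0$, and that the linear parts on $\Lambda$ are unipotent.
Then $\rho=\rho'$.
\end{lem}
\begin{proof}
Let $B$ be a finite symmetric generating set of $\Lambda$.
For $b\in B$, write $aba^{-1}$ as a word $w_b$ in $B$, of length at most $L$.
The linear part of $\tilde\Lambda$ is unipotent, and its flag of iterated fixed spaces is $a$-invariant.
Choose norms on the quotients of this flag which $a$ contracts, and rescale them.
This gives a norm on $\R^d$, numbers $\tau<1<\eta$ with $q=\tau\eta^L<1$, and a ball $D$ around $0$ on which $\rho(a)$ is $\tau$-Lipschitz and all $\rho(b)$, $\rho'(b)$ are $\eta$-Lipschitz.
Shrinking $D$, we may assume that $\rho(a)^{-1}$ is $C$-Lipschitz on $D$, and that the relations $b=a^{-1}w_ba$ hold on $D$ for both homomorphisms.
For every $s$, the number
\[
m_s=\max_{b\in B}\ \sup_{y\in D\setminus\{0\}}\frac{|\rho(b)y-\rho'(b)y|}{|y|^s}
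\]
is finite.
In $\rho(w_b)\rho(a)y$, replace $\rho$ by $\rho'$ one letter at a time.
All intermediate points have norm at most $q|y|$, so $m_s\leq CL\eta^Lq^sm_s$.
Hence $m_s=0$ for large $s$.
\end{proof}

Let $\rho:\Gamma\to\G$ have unipotent linear parts on $\Lambda$.
For each $s$, the $s$-jets of $\rho(\Lambda)$ lie in a unipotent subgroup of $J^s$.
By Malcev's theorem \cite[Theorem 2.11]{Raghunathan}, the homomorphism $\Lambda\to J^s$ extends uniquely to a homomorphism of $N$ into this subgroup.
We obtain a homomorphism $\theta_\rho$ of $\n$ into the formal vector fields, such that $\exp\theta_\rho(\log b)$ is the Taylor series of $\rho(b)$.
By uniqueness,
\begin{equation}\label{eq:equiv}
\rho(a)_*\theta_\rho(\xi)=e^w\theta_\rho(\xi)\qquad(\xi\in\n_w).
\end{equation}
Suppose that $\rho(a)$ has a sink at $0$ and that the values of $\theta_\rho$ are polynomial.
Then $\rho(a)$ and the flows of these fields define a homomorphism $\langle a\rangle N\to\G$.
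By Lemma \ref{lem:flat}, its restriction to $\Gamma$ is $\rho$.
In this case we say that $\theta_\rho$ \emph{generates} $\rho|_\Lambda$.

\begin{prop}\label{prop:nf}
Let $\rho:\Gamma\to\G$ have unipotent linear parts on $\Lambda$, and let $\rho(a)$ have a sink at $0$.
In the coordinates of Theorem \ref{thm:St} {\rm(i)}, we have $\theta_\rho(\n_w)\subset\V_w$, and $\theta_\rho$ generates $\rho|_\Lambda$.
\end{prop}
\begin{proof}
By \eqref{eq:eig}, the eigenvalues of $\rho(a)_*$ on $\V_{w'}$ have modulus $e^{w'}$.
Now use \eqref{eq:equiv}.
\end{proof}

Let $X$ and $l$ be as in Theorem \ref{thm:var}, with the coordinates and weights of Lemma \ref{lem:BB}.
Thus $\theta(E)=E_0$ and $\theta(\n_w)\subset\V_w$.

\begin{prop}\label{prop:nfconv}
Let $\rho_\nu:\Gamma\to\G$ be homomorphisms whose $r$-jets converge to that of $l|_\Gamma$.
For large $\nu$, there are homomorphisms $\theta_\nu$ of $\s$ into the polynomial vector fields, with
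\[
\theta_\nu(E)\in\V_0,\qquad\theta_\nu(\n_w)\subset\V_w,\qquad\theta_\nu\to\theta,
\]
such that $\rho_\nu$ is conjugate in $\G$ to the restriction to $\Gamma$ of the local action of $S$ defined by $\theta_\nu$.
\end{prop}
\begin{proof}
The element $l(a)=\exp E_0$ acts diagonalizably on the Lie algebra of $J^r$, and its centralizer is $Z$.
So $(g,z)\mapsto gzg^{-1}$ is a submersion $J^r\times Z\to J^r$ at $(e,l(a))$.
After conjugating by germs whose $r$-jets tend to $e$, we may assume that $\rho_\nu(a)$ has the $r$-jet of some $z_\nu\in Z$, with $z_\nu\to l(a)$.
Since $(r+1)\lambda_->\lambda_+$, Theorem \ref{thm:St} (ii) lets us arrange $\rho_\nu(a)=z_\nu$ without changing the $r$-jets.
Write $z_\nu=\exp(E_0+W_\nu)$, with $W_\nu\in\V_0$ and $W_\nu\to0$.

By Lemma \ref{lem:unip}, $\theta_{\rho_\nu}$ is defined for large $\nu$. Call it $\theta_\nu$.
Its $r$-jet converges to that of $\theta$, because the logarithm of a unipotent jet is a polynomial function of the jet, and $\log\Lambda$ spans $\n$.

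Let $\xi\in\n_w$.
By \eqref{eq:equiv}, a nonzero component of $\theta_\nu(\xi)$ in $\V_{w'}$ is an eigenvector of $(z_\nu)_*$ with eigenvalue $e^w$.
By \eqref{eq:eig} and the degree bound for $\V_{w'}$, this gives
\[
|w-w'|\leq\epsilon_\nu(1+|w'|),
\]
where $\epsilon_\nu\to0$ does not depend on $w'$.
The weights are discrete, so $w'=w$ for large $\nu$.
Thus $\theta_\nu(\n_w)\subset\V_w$, and $\theta_\nu$ generates $\rho_\nu|_\Lambda$.

Now $(\exp W_\nu)_*$ fixes $\theta_\nu(\xi)$, and $\ad W_\nu$ is small on the finite-dimensional space $\V_w$.
Hence $[W_\nu,\theta_\nu(\xi)]=0$, and $\theta_\nu(E)=E_0+W_\nu$ extends $\theta_\nu$ to $\s$.

Finally, for $w\leq\kappa$ the elements of $\V_w$ have degree at most $r$.
So $\theta_\nu\to\theta$ on these $\n_w$, and they generate $\n$.
\end{proof}

\section{Local rigidity of local actions}\label{s:cx}
This section contains the main step: every $\theta_\nu$ comes from an action on a compact complex manifold.
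We denote the complex structure and the conjugation of $X$ by $J$ and $c$.

\begin{prop}\label{prop:cx}
Let $\theta_\nu$ be as in Proposition \ref{prop:nfconv}.
For large $\nu$, there are a complex structure $J_\nu$ on the smooth manifold $X$ and a $J_\nu$-holomorphic action $l_\nu$ of $S$ such that
\begin{enumerate}
\item $c$ is antiholomorphic for $J_\nu$ and commutes with $l_\nu$,
\item near $o$, we have $J_\nu=J$ and $l_\nu$ is generated by $\theta_\nu$, and
\item $J_\nu$ and the generators of $l_\nu$ converge in $C^\infty$ to $J$ and the generators of $l$.
\end{enumerate}
\end{prop}

Extend $\theta_\nu$ to a homomorphism of $\s_\C$ into the holomorphic vector fields on $\Omega=\C^d$.
For a piecewise smooth path $\gamma$ in $N_\C$ starting at $e$, let $f^\gamma_\nu$ be the time one map of the equation
\[
\dot y=\theta_\nu(\dot\gamma\gamma^{-1})(y).
\]
Since $\theta_\nu$ is a homomorphism, we have, wherever $f_\nu^\gamma$ is defined,
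\begin{equation}\label{eq:Ad}
(f^\gamma_\nu)_*\theta_\nu(Y)=\theta_\nu(\Ad(\gamma(1))Y)\qquad(Y\in\s_\C).
\end{equation}
Call $\gamma$ \emph{admissible} at $x\in\Omega$ if $l(\gamma(t))x\in\Omega$ for all $t$.
In this case there is a ball around $x$ on which $f^\gamma_\nu$ is defined for large $\nu$ and converges uniformly to $l(\gamma(1))$.

\begin{lem}\label{lem:mono}
If $\gamma$ is a loop which is admissible at $x$, then $f^\gamma_\nu$ is the identity on this ball for large $\nu$.
\end{lem}
\begin{proof}
The open orbit of $N_\C$ is dense, so it contains a point $p$ of the ball.
By Lemma \ref{lem:open}, there is $Y\in\Ad(N_\C)E$ such that $p$ is a nondegenerate zero of $\theta(Y)$.
For large $\nu$, the field $\theta_\nu(Y)$ has exactly one zero $p_\nu$ in a fixed small neighborhood of $p$, and $p_\nu\to p$.

By \eqref{eq:Ad}, $f^\gamma_\nu$ preserves every field in $\theta_\nu(\s_\C)$.
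It therefore maps $p_\nu$ to a zero of $\theta_\nu(Y)$.
Since $f^\gamma_\nu$ tends to the identity, this zero is $p_\nu$.
The fields in $\theta_\nu(\n_\C)$ span the tangent space at $p_\nu$, and their flows commute with $f^\gamma_\nu$.
So $f^\gamma_\nu$ is the identity near $p_\nu$, and hence on the ball.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cx}]
\emph{Transition maps.}
Fix $n\in N$ and $x\in\Omega\cap n^{-1}\Omega$.
The set of $n'\in N_\C$ with $l(n')x\in\Omega$ is Zariski open in an affine space, so it is connected.
Hence there is a path $\gamma$ from $e$ to $n$ which is admissible at $x$.
By Lemma \ref{lem:mono}, for any two such paths the maps $f^\gamma_\nu$ agree on a fixed neighborhood of $x$ once $\nu$ is large.

Given a compact subset of $\Omega\cap n^{-1}\Omega$, cover it by finitely many closed balls, each with its own path.
The pairwise intersections are compact, so for large $\nu$ the maps agree near them.
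We obtain holomorphic maps $F_\nu(n)$, defined on a fixed neighborhood of the compact set and converging to $l(n)$.
Apply Lemma \ref{lem:mono} to concatenations and to complex conjugates of paths.
It shows that, on any given compact set on which the unperturbed expressions are defined, for large $\nu$,
\begin{equation}\label{eq:coc}
F_\nu(e)=\mathrm{id},\qquad F_\nu(n'n)=F_\nu(n')F_\nu(n),\qquad F_\nu(n)c=cF_\nu(n).
\end{equation}

\emph{Charts.}
We use the inductive gluing familiar from the Ehresmann--Thurston theorem.
Take $n_1=e,\dots,n_m$ from Lemma \ref{lem:BB}.
Put $V_i^k=n_i^{-1}\{y\in\Omega:|y|<R+m-k\}$ for $1\leq k\leq m$, with $R$ so large that the sets $V_i=V_i^m$ cover $X$.
We construct smooth maps $\phi_i^\nu:V_i\to\Omega$ which commute with $c$, converge to $l(n_i)$ in $C^\infty$, and satisfy
\begin{equation}\label{eq:charts}
\phi_i^\nu=F_\nu(n_in_j^{-1})\circ\phi_j^\nu\quad\text{on }V_i\cap V_j .
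\end{equation}

Let $\phi_1^\nu$ be the inclusion of $V_1^1$.
Suppose that the maps $\phi_j^\nu$, $j<i$, have been constructed with these properties on the sets $V_j^{i-1}$.
By \eqref{eq:coc}, the maps $F_\nu(n_in_j^{-1})\circ\phi_j^\nu$ fit together to a map $\psi$ on $V_i^{i-1}\cap\bigcup_{j<i}V_j^{i-1}$.
Choose a $c$-invariant smooth function $\chi$, independent of $\nu$, which is supported in $\bigcup_{j<i}V_j^{i-1}$ and equals $1$ on $\bigcup_{j<i}V_j^i$.
Put
\[
\phi_i^\nu=\chi\psi+(1-\chi)\,l(n_i),
\]
and restrict all the maps to the sets $V_j^i$.
This completes the induction.

\emph{The structure and the action.}
For large $\nu$, the $\phi_i^\nu$ are local diffeomorphisms.
By \eqref{eq:charts}, they pull back the complex structure of $\Omega$ to a single complex structure $J_\nu$ on $X$.
By \eqref{eq:Ad}, for $Y\in\s$ the fields $(\phi_i^\nu)^*\theta_\nu(\Ad(n_i)Y)$ agree on the overlaps.
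They define a homomorphism of $\s$ into the $c$-invariant holomorphic vector fields of $(X,J_\nu)$.
As $X$ is compact and $S$ is simply connected, it integrates to an action $l_\nu$.
Properties (i)--(iii) hold by construction.
\end{proof}

\begin{cor}\label{cor:cx}
For large $\nu$, the triple $(X,J_\nu,c)$ is a real projective variety.
If $H^1(X,T_X)=0$, then $l_\nu$ is conjugate, by a diffeomorphism commuting with $c$, to a homomorphism $\iota_\nu:S\to\Aut(X)(\R)$, and $\iota_\nu\to l$.
\end{cor}
\begin{proof}
Since $X$ contains $\Omega$, it is rational, and $H^2(X,\mathcal{O})=0$.
So $(X,J_\nu)$ is projective by Theorem \ref{thm:def}.
An antiholomorphic involution of a projective manifold defines a real projective variety.

Assume $H^1(X,T_X)=0$, and take $f_\nu$ from Theorem \ref{thm:def}.
The involutions $c_\nu=f_\nu^{-1}cf_\nu$ converge to $c$ in the Lie group of holomorphic and antiholomorphic automorphisms of $(X,J)$.
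Write $c_\nu c=\exp(2Y_\nu)$ with $Y_\nu\to0$.
Then $\Ad(c)Y_\nu=-Y_\nu$, so $c_\nu=\exp(Y_\nu)\,c\exp(-Y_\nu)$.
Replacing $f_\nu$ by $f_\nu\exp(Y_\nu)$, we may assume that $f_\nu$ commutes with $c$.
Put $\iota_\nu=f_\nu^{-1}l_\nu f_\nu$.
\end{proof}

\section{Local rigidity of group actions}\label{s:act}
It remains to pass from the fixed point to the whole manifold.
For a smooth action $\rho$ of $\Gamma$ on $M$, let $M'$ be the set of points having a neighborhood $U$ such that the map $\tilde\Lambda\times U\to M$ extends smoothly to $N\times U$.
The set $M'$ is open and $\Gamma$-invariant.
Since $\tilde\Lambda$ is dense, the extensions define a smooth action $\bar\rho$ of $\langle a\rangle N$ on $M'$.

\begin{lem}\label{lem:ext}
Suppose that $\rho$ has a common fixed point which is a sink of $\rho(a)$, and that the germ of $\rho|_\Lambda$ there is generated by vector fields $\theta_\rho$ as in Section \ref{s:nf}.
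Then $M'$ contains the basin of the sink, and near the sink $\bar\rho|_N$ is generated by $\theta_\rho$.
\end{lem}
\begin{proof}
Extend $\theta_\rho$ to the basin by \eqref{eq:equiv}, and write $n\cdot x$ for the resulting local action of $N$.
Choose a relatively compact open neighborhood $D$ of $e$ with $D\Lambda=N$, and put $B=\Lambda\cap D^{-1}D$.
Let $K$ be a compact subset of the basin.
For large $j$, the set $\rho(a)^jK$ is close to the sink, so
\[
\rho(b)x=b\cdot x\qquad(b\in a^{-j}Ba^j,\ x\in K).
\]

Given a point of the basin, choose a neighborhood $U$ of it and connected neighborhoods $W\Subset W'$ of $e$, so that the local action is defined on $W'\times U$ and takes values in some such $K$.
Let $b\in W\cap\tilde\Lambda$.
For large $j$, cover a path from $e$ to $b$ in $W$ by right translates of the small set $a^{-j}Da^j$ under $a^{-j}\Lambda a^j$.
We get a chain $e=b_0,\dots,b_s=b$ in $W'$ with $b_{t+1}b_t^{-1}\in a^{-j}Ba^j$.
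By induction on $t$, we have $\rho(b_t)x=b_t\cdot x$ for $x\in U$.
So the action extends smoothly to $W\times U$, and by translation to $N\times U$.
\end{proof}

\begin{prop}\label{prop:glob}
Let $l'$ be a smooth action of $S$ on a closed connected manifold $M_0$, with a common fixed point $o$ which is a sink of $l'(a)$.
Assume that every $N$-orbit meets the basin $\Omega_0$ of $o$, and that the union of the open $N$-orbits is dense.
Let $\rho$ be a smooth action of $\,\Gamma$ on a connected manifold $M$, whose germ at a common fixed point $o'$ is conjugate to the germ of $l'|_\Gamma$ at $o$.
If $\rho(a)$ has at most one source, then $\rho$ is smoothly conjugate to $l'|_\Gamma$.
\end{prop}
\begin{proof}
By $a$-equivariance, the local conjugacy extends to a diffeomorphism $h$ from $\Omega_0$ onto the basin of $o'$.
By Lemma \ref{lem:ext}, $h$ takes the generators of $l'|_N$ to those of $\bar\rho|_N$.
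For $x\in M_0$, the set $N_x=\{n\in N:l'(n)x\in\Omega_0\}$ is open and nonempty, and the function
\[
\psi_x(n)=\bar\rho(n)^{-1}h(l'(n)x)
\]
is locally constant on it.
The set $N_x$ need not be connected, but we claim that $\psi_x$ is constant.

The set of $x$ for which the claim holds is closed and $N$-invariant.
By Lemma \ref{lem:open}, it is therefore enough to treat a point $x$ which has open $N$-orbit and is fixed by $\exp(\R E)$.
Then $N_x$ is invariant under conjugation by $\exp(tE)$, so
\[
\psi_x(n)=\psi_x(ana^{-1})=\rho(a)\psi_x(n).
\]
Thus $\psi_x(n)$ is a fixed point of $\rho(a)$ with open $N$-orbit, hence a source.
There is only one source, and the claim follows.

Let $H(x)$ be the value of $\psi_x$.
Then $H:M_0\to M$ is a local diffeomorphism which extends $h$ and is $\langle a\rangle N$-equivariant.
It is a covering, since $M_0$ is compact and $M$ is connected.
The fiber $H^{-1}(o')$ is finite and $N$-invariant, so it consists of fixed points of $N$.
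These lie in $\Omega_0$, where $H$ is injective.
Hence $H$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
The assertion on $o$ is Lemma \ref{lem:BB} (i).
Let $\rho_\nu$ be actions satisfying (ii), whose $r$-jets at common fixed points converge to that of $l|_\Gamma$.
It suffices to prove the conclusion for large $\nu$.
By Propositions \ref{prop:nfconv} and \ref{prop:cx}, the germ of $\rho_\nu$ is conjugate to the germ at $o$ of the action $l_\nu|_\Gamma$ on $M_0=X(\R)$.

We check the assumptions of Proposition \ref{prop:glob} for $l_\nu$.
A small ball around $o$ lies in the basin of $l_\nu(a)$ for large $\nu$.
By Lemma \ref{lem:BB}, for some $j$ its preimages under the maps $l(a^jn_i)$ cover $M_0$.
This remains true for $l_\nu$, so every $N$-orbit meets the basin.
The generators of $l_\nu|_N$ are analytic for the structure induced by $J_\nu$, and they span the tangent space at some point.
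As $M_0$ is connected, they span it on a dense set.
So $\rho_\nu$ is conjugate to $l_\nu|_\Gamma$, and Corollary \ref{cor:cx} gives the conclusion.

Finally, let $\rho$ be $C^r$-close to $l|_\Gamma$ on $X(\R)$.
Condition (ii) is Lemma \ref{lem:BB} (iii).
Stowe's theorem \cite{Stowe} says that a common fixed point $o$ of a finitely generated group persists, as a nearby common fixed point, under $C^1$-small perturbations if $H^1(\Gamma,T_o)=0$.
This vanishing is Lemma \ref{lem:H1G}.
Centering the chart at the new fixed point, we get (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:flag}, Bott's theorem and Theorem \ref{thm:var}, $\rho$ is conjugate to the restriction of a homomorphism $\iota:S\to\hat G$ close to $l$.

Assume $\hat G=G$.
After a small conjugation, $d\iota(E)=E+W$ with $W\in\g_0$ small.
The $w$-eigenspace of $\ad(E+W)$ is contained in $\n_w$, and it contains $d\iota(\n_w)$.
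Comparing dimensions, we get $d\iota(\n_w)=\n_w$ and $[W,\n]=0$.
By duality, $W$ also centralizes the opposite algebra $\n_-$.
The action is faithful and $l(a)$ has a sink, so $E$ has a nonzero component in every simple ideal.
Hence $\n$ and $\n_-$ generate $\g$, and $W=0$.
Thus $\iota(a)=a$, and $\iota|_N$ is an automorphism of $N$ commuting with $a$.
In particular, $\iota(\Gamma)$ is a standard subgroup.
\end{proof}

Corollary \ref{cor:main} follows from Lemma \ref{lem:H1n} and the next proposition, which holds in every rank.

\begin{prop}
In Theorem \ref{thm:main}, assume $\hat G=G$.
If $H^1(\n,\g)^a=0$, then $l|_\Gamma$ is $C^r$-locally rigid.
Otherwise it is not $C^\infty$-locally rigid.
\end{prop}
\begin{proof}
Let $\mathcal{A}$ be the group of automorphisms of $N$ commuting with $a$.
For $\phi\in\mathcal{A}$, define $\iota_\phi:\Gamma\to G$ by $\iota_\phi(a)=a$ and $\iota_\phi|_\Lambda=\phi$.
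We have just seen that every action close to $l|_\Gamma$ is conjugate to $l\circ\iota_\phi$ with $\phi$ close to the identity.
An $a$-invariant cocycle $\n\to\g$ takes values in $\n$, so
\[
H^1(\n,\g)^a=\operatorname{Lie}(\mathcal{A})/\ad\g_0 .
\]
If this space is zero, then $\phi$ is induced by an element of $\exp\g_0$, and the first claim follows.

Suppose now that a smooth diffeomorphism $h$ conjugates $l|_\Gamma$ to $l\circ\iota_\phi$.
It commutes with $l(a)$, so it fixes $o$ and preserves $\Omega(\R)$.
Differentiate $h=l(a)^{-j}h\,l(a)^j$ and let $j\to\infty$.
This shows that the derivatives of $h$ of order greater than $\lambda_+/\lambda_-$ vanish on $\Omega(\R)$.
So $h$ is polynomial there, and it defines a rational map of $X$ which is regular on $\Omega$.
By density of $\tilde\Lambda$, we have $h\circ l(n)=l(\phi(n))\circ h$ for all $n\in N$.
Hence $h$ is regular on $\bigcup n_i^{-1}\Omega=X$, and so is $h^{-1}$.

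Thus $\phi$ is induced by the centralizer of $a$ in $\Aut(X)(\R)$.
This group has Lie algebra $\g_0$ and finitely many components.
If $H^1(\n,\g)^a\neq0$, there are $\phi\in\mathcal{A}$ arbitrarily close to the identity which are not induced by it.
\end{proof}

\section{Algebraicity of group actions}\label{s:glob}
\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\Lambda'\subset\Lambda$ be the subgroup of elements with unipotent linear part at the sink.
By Lemma \ref{lem:unip}, $\Gamma'=\langle a,\Lambda'\rangle$ is a standard group.
The subgroup $\tilde\Lambda'$ is normal in $\Gamma$ and has finite index in $\tilde\Lambda$.

Apply Proposition \ref{prop:nf} and Lemma \ref{lem:ext} to $\Gamma'$.
The resulting set $M'$ contains the basin $\Omega_0$ of the sink, and it is $\Gamma$-invariant by normality.
So $M'=M$, and we get a smooth action of $N$ on $M$, which we write $(n,x)\mapsto nx$.
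It satisfies $\rho(g)(nx)=(gng^{-1})\rho(g)x$ for all $g\in\Gamma$.
By $a$-equivariance, the normal form chart extends to an identification $\Omega_0=\R^d$.
In it, $\rho(a)\in Z$, and $N$ is generated by polynomial fields $\theta(\xi)$.
Putting $\theta(E)=E_0$ extends $\theta$ to $\s$.

\emph{The open orbit.}
Let $x_+$ be the given source, $U$ its basin, and $O=Nx_+$.
Choose an $E$-invariant complement $\n'$ in $\n$ to the isotropy algebra of $x_+$.
The map $\xi\mapsto\exp(\xi)x_+$ on $\n'$ is $a$-equivariant, and near $0$ it parametrizes the local orbit.
By equivariance, it is an injective immersion with image $O\subset U$.
It is proper as a map into $U$, because $\rho(a)^{-j}$ contracts compact subsets of $U$ to $x_+$.

The dense set $\rho(\Gamma)x_+$ is covered by finitely many translates of $O$.
So the closed submanifold $O$ of $U$ has dimension $d$, and $O=U$.
Thus $O$ is dense and simply connected.
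In particular, it is the only open orbit, and $O=N/N_0$ with $N_0$ connected.
The set $O\cap\Omega_0$ is the set where $\theta(\n)$ spans the tangent space.
It is the complement of an algebraic set, and so it has finitely many components.

\emph{Comparison of the two charts.}
Conjugation by $\exp(tE)$ defines a vector field $E_O$ on $N/N_0$, whose only zero is $x_+$.
On $O\cap\Omega_0$, the field $E_0-E_O$ commutes with $\theta(\n)$ and is invariant under $\rho(a)$.
Since $N_0$ is connected, on each component it is the restriction of an $N$-invariant field on $O$.
This field is invariant under a power of $\rho(a)$.
So it vanishes at the source $x_+$, and hence everywhere.
Therefore $E_0=E_O$ on $O\cap\Omega_0$, and for $y\in O\cap\Omega_0$ and $n\in N$,
\[
y=nx_+\iff\theta(\Ad(n)E)(y)=0 .
\]
This is a semialgebraic condition on $(n,y)$, in exponential coordinates on $N$.

\emph{The atlas.}
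Each $\rho(g)$ preserves $O$, and $\rho(g)(nx_+)=gng^{-1}n_gx_+$ for some $n_g\in N$.
So the restriction of $\rho(g)$ to $O\cap\Omega_0\cap\rho(g)^{-1}\Omega_0$ has a semialgebraic graph.
Since $O$ is dense, taking closures shows that $\rho(g)$ is semialgebraic on every ball in $\Omega_0\cap\rho(g)^{-1}\Omega_0$.
A smooth semialgebraic function is real analytic \cite[Proposition 8.1.8]{BCR}.
The charts $\rho(g):\rho(g)^{-1}\Omega_0\to\R^d$ cover $M$, and finitely many of them form the required atlas.
\end{proof}

\end{document}
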